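\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{que}[lem]{Question}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Q}{\mathsf{Q}}
\begin{document}

\title{A Liouville theorem for 2D wave maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Liouville theorem for smooth finite energy wave maps from $\mathbb{R}^{1+2}$ into a sphere, with no symmetry, smallness or decay assumption. Suppose that the energy is asymptotically contained in a disc of radius $t^\alpha$, for some $\alpha<1$, as $t\to+\infty$, and in a disc of radius $o(|t|)$ as $t\to-\infty$. Then the wave map is a Lorentz transform of a harmonic map. The main step shows that the absence of radiation forces an almost optimal decay of the energy at spatial infinity.
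\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a rigidity property of wave maps $u:\R^{1+2}_{t,x}\to\Sp^m\subset\R^{m+1}$, that is, of solutions to
\begin{equation}\label{wm}
\Box u=(-\partial_t^2+\Delta)u=-(|\nabla u|^2-|\partial_tu|^2)u.
\end{equation}
Throughout our statements and proofs, a \emph{wave map} is a smooth solution to \eqref{wm} on all of $\R^{1+2}$ with finite energy. Writing $\partial=(\partial_t,\nabla)$, the conserved energy and momentum are
\[
E=\int e\,dx,\quad e=\tfrac12|\partial u|^2;\qquad \Pi=\int p\,dx,\quad p=-\partial_tu\cdot\nabla u .
\]
The time independent wave maps are the harmonic maps, constants included. We call their Lorentz transforms \emph{solitons}.

A soliton keeps its energy near a moving point for all time. We prove that no other wave map does so, even if the region that holds the energy is allowed to grow like $|t|^\alpha$ with $\alpha<1$. Nothing is assumed about the solution inside this region. It may contain any number of bubbles, at any scales.

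\subsection{Wave maps}
\subsubsection{Global dynamics}
The equation \eqref{wm} is energy critical. Tao \cite{tao2}, building on Tataru \cite{tataru}, proved that data of small energy have global smooth solutions. For large data, Sterbenz and Tataru \cite{st} showed that a solution which blows up or fails to scatter converges locally to a nontrivial soliton, after rescaling and along a sequence of times. For the sphere, Grinis \cite{grinis} proved that along such a sequence all the energy strictly inside the light cone is carried by solitons. Duyckaerts, Jia, Kenig and Merle \cite{djkm} described the blowup of solutions whose energy is slightly above that of the ground state.

\subsubsection{Pure multi-bubbles}
A solution is a pure multi-bubble in one time direction if it approaches a superposition of rescaled harmonic maps, with no radiation. Equivariant examples were constructed by Jendrej \cite{jendrej} and by Hwang and Kim \cite{hk}. Jendrej and Lawrie \cite{jl1} proved that an equivariant pure two-bubble scatters in the opposite time direction. They later showed that an equivariant wave map which is a pure multi-bubble in both time directions is stationary \cite[Proposition 1.6]{jl2}; see also \cite{dkmm} for the corotational case. These proofs use the classification of equivariant harmonic maps and the modulation equations for the scales of the bubbles.

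\subsection{Liouville theorems}
We measure the spreading of a wave map by
\[
H(t,R):=\inf_{y\in\R^2}\int_{|x-y|>R}e(t,x)\,dx .
\]

\begin{que}\label{que}
Suppose that $\sup_{t\in\R}H(t,R)\to0$ as $R\to\infty$. Must $u$ be a soliton?
\end{que}

A counterexample would be a breather, in the widest sense of the word, or an elastic collision of bubbles. Statements of this type go back to Martel and Merle \cite{mm}, who treated solutions of the critical generalized KdV equation close to a soliton. For wave maps into hyperbolic spaces, where there are no nontrivial solitons, the triviality of solutions with compact trajectories is a main step in the work of Tao \cite{tao3} and of Krieger and Schlag \cite{ks}. For the energy critical semilinear wave equation, Duyckaerts, Kenig and Merle \cite{dkm2} conjectured that solutions with compact trajectories are solitons, and proved this under a nondegeneracy assumption. Chen, Holmer and Shen \cite{chs} recently removed that assumption in three dimensions. As far as we know, Question \ref{que} has been open for wave maps into spheres without symmetry, already for $\Sp^2$.

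A localized solution sends no energy to null infinity. We use the following terminology.

\begin{defn}
A wave map is \emph{nonradiative} as $t\to+\infty$ (or $t\to-\infty$) if, for every $A>0$, we have $\int_{|x|>|t|-A}e(t,x)\,dx\to0$ in that limit. It is \emph{nonradiative} if this holds in both limits.
\end{defn}

\subsection{The main theorems}
Our first theorem gives an affirmative answer to Question \ref{que}, under a much weaker assumption.

\begin{thm}\label{mthm1}
Let $u:\R^{1+2}\to\Sp^m$ be a wave map. Suppose that
\begin{equation}\label{hypa}
\lim_{t\to+\infty}H(t,t^\alpha)=0\qquad\text{for some }\alpha\in(0,1),
\end{equation}
and that
\begin{equation}\label{hypb}
\lim_{t\to-\infty}H(t,\eta|t|)=0\qquad\text{for every }\eta>0.
\end{equation}
Then $u$ is a soliton.
\end{thm}

We deduce Theorem \ref{mthm1} from the next theorem, which turns qualitative assumptions into a rate of decay.

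\begin{thm}\label{mthm2}
Let $u:\R^{1+2}\to\Sp^m$ be a wave map with $\Pi=0$. Suppose that \eqref{hypa} holds and that $u$ is nonradiative as $t\to-\infty$. Then for every $\eta>0$ there is a constant $C=C(u,\eta)$ such that
\begin{equation}\label{decay}
\sup_{0\le t\le T}\int\min(|x|,T)^2\,e(t,x)\,dx\le CT^\eta,\qquad T\geq1.
\end{equation}
\end{thm}

We make some comments on these statements.

\begin{rmk}
Theorem \ref{mthm1} contains the following two results. In both, $\lambda(t)>0$ satisfies $\lambda(t)=O(t^\beta)$ for some $\beta<1$ as $t\to+\infty$, and $\lambda(t)=o(|t|)$ as $t\to-\infty$.
\begin{enumerate}[(i)]
\item If $\{\lambda(t)\,\partial u(t,y(t)+\lambda(t)\,\cdot):t\in\R\}$ is precompact in $L^2$ for some $y(t)$, then $u$ is a soliton.
\item If $u$ is a pure multi-bubble in both time directions, and the scales of the bubbles and their mutual distances are at most $\lambda(t)$, then $u$ is a soliton.
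\end{enumerate}
\end{rmk}

\begin{rmk}
One cannot take $\eta=0$ in Theorem \ref{mthm2}. A harmonic map of degree one has $e\sim|x|^{-4}$ at infinity, so the left side of \eqref{decay} grows like $\log T$.
\end{rmk}

\begin{rmk}
We expect Theorem \ref{mthm1} to hold when \eqref{hypa} is replaced by the analogue of \eqref{hypb} for $t\to+\infty$, as it does in the equivariant case. We do not prove this. In particular, we do not treat compact trajectories with an arbitrary scale $\lambda(t)$. The restriction to the sphere enters through the conservation law \eqref{noether} and through the explicit gauge in Proposition \ref{tao}.
\end{rmk}

\subsection{Idea of the proofs}
If $\int|x|\,e(0,x)\,dx<\infty$, then a Morawetz identity, applied both towards the future and towards the past, shows that $\partial_tu=0$ in the rest frame. The difficulty is to obtain this decay. Deriving decay from the absence of radiation in both time directions is a familiar strategy; see for instance \cite{kv} and the channel of energy method of \cite{dkm1}. It meets two obstacles here. The basic exterior energy inequality fails in even dimensions \cite{cks}, and even a small wave map is close to a free wave only one frequency at a time, after a gauge transform.

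In Section \ref{sec3} we cut out the large part of $u$ at two different times. This gives two small wave maps, each equal to $u$ outside a double cone. As in \cite{djkm}, we use Tao's gauge to compare their dyadic pieces with free waves. Every light ray escapes from the later cone in the future or from the earlier cone in the past. The two gauges are different, but their quotient has gradient $O(1/|x|)$, and this is enough to combine the two pieces of information. We find that little high frequency energy lies far from the large part of $u$.

In Section \ref{sec4} we use the conservation law of the sphere to show that low frequencies cross the large part of $u$ almost freely. An iteration then gives decay with a small positive exponent. In Section \ref{sec5} a rescaling argument improves the exponent, and we finish the proofs.

\section{Preliminaries}

\subsection{Notations}
We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$. The constant may depend on $m$ and, in Sections \ref{sec4} and \ref{sec5}, on $u$ and $\alpha$. Other dependences are shown by subscripts. The notation $A\ll_L1$ means that $A$ is sufficiently small in terms of $L$. We put $r=|x|$, and $\norm{\cdot}$ is the norm of $L^2(\R^2)$. Greek indices $\mu,\nu$ are raised with the metric $(g^{\mu\nu})=\mathrm{diag}(-1,1,1)$.

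We fix smooth radial functions $\zeta,\chi:\R^2\to[0,1]$. Here $\zeta=1$ for $r\le1$ and $\zeta$ is supported in $\{r<2\}$, while $\chi=0$ for $r\le3$ and $\chi=1$ for $r\geq4$. We set $\chi_{y,R}(x)=\chi((x-y)/R)$.

The Littlewood--Paley projections $P_k$ act in $x$ and have symbols supported in $2^{k-1}\le|\xi|\le2^{k+1}$. The symbol of $\wt P_k$ is radial, equals $1$ there, and is supported in $2^{k-2}\le|\xi|\le2^{k+2}$. For a real vector valued function $w$ we set
\[
\Psi_k[w]:=P_k(\partial_tw-i|D|w)=Z_kP_k\partial w,\qquad Z_k(f_0,f'):=\wt P_k(f_0+i|D|^{-1}\mathrm{div}f').
\]
Then $\norm{\Psi_k[w]}=\norm{P_k\partial w}$ and $(\partial_t+i|D|)\Psi_k[w]=-P_k\Box w$. Conversely,
\begin{equation}\label{inv}
P_k\partial_tw=\mathrm{Re}\,\Psi_k[w],\qquad P_k\nabla w=-\wt P_k\nabla|D|^{-1}\mathrm{Im}\,\Psi_k[w].
\end{equation}

Fix $\sigma\in(0,1/10)$ small enough for Proposition \ref{tao} below. An \emph{envelope} is a nonnegative sequence $c\in\ell^2(\mathbb Z)$ with $c_i\le2^{\sigma|i-j|}c_j$. It \emph{dominates} $f\in L^2$ if $\norm{P_jf}\le c_j$ for all $j$. Each $f$ is dominated by
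\[
c_j[f]:=\sum_i2^{-\sigma|i-j|}\norm{P_if},\qquad\text{and}\qquad\norm{c[f]}_{\ell^2}\lesssim\norm f .
\]

\subsection{Conservation laws}
The stress-energy tensor
\[
\Theta^{\mu\nu}=\partial^\mu u\cdot\partial^\nu u-\tfrac12g^{\mu\nu}(|\nabla u|^2-|\partial_tu|^2)
\]
is divergence free and satisfies the dominant energy condition. We have $\Theta^{00}=e$, $\Theta^{0i}=p_i$ and $\Theta^{11}+\Theta^{22}=|\partial_tu|^2$. In particular we have the energy inequality
\begin{equation}\label{ei}
\int_{|x-y|>R+|t-s|}e(t,x)\,dx\le\int_{|x-y|>R}e(s,x)\,dx .
\end{equation}
If $\psi$ is smooth and, locally in $t$, compactly supported in $x$, then
\begin{equation}\label{second}
\frac{d^2}{dt^2}\int\psi e\,dx=\int\Theta^{\mu\nu}\partial_\mu\partial_\nu\psi\,dx .
\end{equation}
For $T>0$ and $r<t+T$, put
\begin{equation}\label{rho}
\tau=t+T,\qquad\rho=\sqrt{\tau^2-r^2},\qquad X=\rho^{-1}(\tau\partial_t+x\cdot\nabla).
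\end{equation}
Since $\partial_\mu\partial_\nu\rho=-\rho^{-1}(g_{\mu\nu}+X_\mu X_\nu)$, we obtain the Morawetz identity used in \cite{st}:
\begin{equation}\label{mor}
\Theta^{\mu\nu}\partial_\mu\partial_\nu\rho=-\rho^{-1}|Xu|^2 .
\end{equation}
We also use the conservation law of Shatah \cite{shatah}. The matrices $\Omega_\mu=u\,\partial_\mu u^\top-\partial_\mu u\,u^\top$ satisfy
\begin{equation}\label{noether}
\partial^\mu\Omega_\mu=0,\qquad\Box u=-\Omega_\mu\partial^\mu u .
\end{equation}

\subsection{The center of the energy}
Both theorems are trivial if $E=0$. From now on we assume $E>0$ and set $v=\Pi/E$.

\begin{lem}\label{center}
We have $|v|<1$. If $\int_{|x-y_i|>R}e(t_i,x)\,dx\le\delta<E/2$ for $i=1,2$, then
\[
|y_2-y_1-v(t_2-t_1)|\lesssim R+E^{-1}\delta\,|t_2-t_1| .
\]
\end{lem}
\begin{proof}
For $\omega\in\Sp^1$ we have $2(E-\Pi\cdot\omega)=\norm{\partial_tu+\omega\cdot\nabla u}^2+\norm{\omega^\perp\cdot\nabla u}^2$. If this vanishes, then $e$ is invariant in the direction $\omega^\perp$, so $E=0$. Hence $|v|<1$.

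Take $y_1=0$ and put $d=|t_2-t_1|$. By \eqref{ei}, the energy outside $B(0,R+d)$ is at most $\delta$ between the times $t_1$ and $t_2$. As $2\delta<E$, this disc meets $B(y_2,R)$. So $\varphi(x)=x\,\zeta(x/(3R+d))$ equals $x$ on both discs. It follows that
\[
\frac d{dt}\int\varphi e\,dx=\Pi+O(\delta),\qquad\int\varphi e(t_i)\,dx=Ey_i+O(RE+\delta d).
\]
Integrating in time gives the claim.
\end{proof}

Apply the lemma with $t_1=0$, $y_1=0$ and $R$ a small multiple of $|t_2|$. We see that \eqref{hypa} and \eqref{hypb} imply, as $t\to+\infty$ and $t\to-\infty$ respectively,
\begin{equation}\label{line}
\int_{|x-vt|>\eta|t|}e(t,x)\,dx\to0\qquad\text{for every }\eta>0 .
\end{equation}
In particular, each of these assumptions makes $u$ nonradiative in the corresponding limit.

\begin{lem}\label{boost}
It suffices to prove Theorem \ref{mthm1} when $\Pi=0$.
\end{lem}
\begin{proof}
Let $u'$ be $u$ written in the Lorentz frame with velocity $v$. The time slices of this frame are the planes $\Sigma_s=\{t-v\cdot x=s\}$. By the divergence theorem, $u'$ has finite energy and $(E,\Pi)$ transforms as a vector. So $u'$ has zero momentum.

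Suppose that $Y=(t_1,y_1)$ lies within distance $R$ of $\Sigma_s$. The points of $\Sigma_s$ at distance more than $C_vR$ from $Y$ satisfy $|x-y_1|>R+|t-t_1|$. By the energy inequality, the integral of $|\partial u|^2$ over this part of $\Sigma_s$ is $\lesssim_v\int_{|x-y_1|>R}e(t_1)\,dx$. Taking $Y=(t_1,vt_1)\in\Sigma_s$ and using \eqref{line}, we get \eqref{hypb} for $u'$.

Next choose $y_n$ with $\int_{|x-y_n|>n^\alpha}e(n)\,dx\to0$. Lemma \ref{center} gives $y_n=vn+o(n)$ and $|y_{n+1}-y_n|\lesssim n^\alpha$. Hence for large $s$ the plane $\Sigma_s$ passes within $O(n^\alpha)$ of a point $(n,y_n)$ with $n$ comparable to $s$. This gives \eqref{hypa} for $u'$, with any exponent in $(\alpha,1)$.
\end{proof}

\subsection{Wave maps with small energy}
Data are called \emph{classical} if they are smooth and agree with those of a constant map outside a compact set. For a map $U$ into $\Sp^m$, define the antisymmetric matrices
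\[
B_j[U]:=(P_{<j}U)(P_jU)^\top-(P_jU)(P_{<j}U)^\top .
\]
The following result is the only deep fact about \eqref{wm} that we use.

\begin{prop}[Tao \cite{tao2}]\label{tao}
There is $\eps_0>0$ with the following property. Suppose that $U$ has classical data and that $\partial U(0)$ is dominated by an envelope $c$ with $\norm c_{\ell^2}\le\eps\le\eps_0$.
\begin{enumerate}[\rm(i)]
\item The solution $U$ to \eqref{wm} is global and smooth, and $\norm{P_j\partial U(t)}\lesssim c_j$ for all $j$ and $t$.
\item Fix $T>0$ and let $N$ be sufficiently large. Put $G_j=\Id$ for $j\le-N$ and
\begin{equation}\label{rec}
G_j=G_{j-1}(\Id+B_j[U])
\end{equation}
for $-N<j\le0$. Let $w=G_0P_0U$, and let $w_L$ be the free wave with the same data as $w$ at $t=0$. Then $\norm{\partial(w-w_L)(t)}\lesssim\eps c_0$ for $|t|\le T$.
\end{enumerate}
The constants do not depend on $\eps$, $T$ or $N$.
\end{prop}

For part (i) in this form, see also \cite[Theorem 2.3]{djkm}. Part (ii) is the main step in the proof of \cite[Theorem 2]{tao2}, namely the bound $\norm{\Box w}_{N_0}\lesssim\eps c_0$ in Tao's space $N_0$, combined with the linear estimate for that space. It is used in the same way in \cite[Section 3]{djkm}.

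Bernstein's inequality gives $|B_j|+2^{-j}|\partial B_j|\lesssim c_j$. Since $(\Id+B_j)(\Id+B_j)^\top=\Id-B_j^2$, an induction gives
\begin{equation}\label{gb}
|G_jG_j^\top-\Id|+2^{-j}|\partial G_j|\lesssim\eps .
\end{equation}
In the references, some frequency indices in the definitions of $B_j$, $G_j$ and $w$ are shifted by a fixed integer. This changes each step of \eqref{rec} by $O(c_j^2)$. So it changes the gauge by $O(\eps)$ in $L^\infty$ and $\partial w$ by $O(\eps c_0)$ in $L^\infty_tL^2_x$, and it does not affect (ii).

We now remove the large part of a wave map by a standard extension argument.

\begin{lem}\label{ext}
Let $u$ be a wave map, and suppose that $h=\norm{\partial u(t_1)}_{L^2(|x-y|>d)}$ is sufficiently small. Then there is a wave map $U$ with $\norm{\partial U(t_1)}\lesssim h$ such that $U=u$ for $|x-y|\geq2d+|t-t_1|$. Moreover, $Cc[\partial U(t_1)]$ dominates $\partial U(t)$ for all $t$.
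\end{lem}
\begin{proof}
Take $t_1=0$ and $y=0$. There is $d'\in(d,3d/2)$ with $d'\int_{r=d'}|\nabla u|^2\lesssim h^2$. On this circle $u(0)$ stays within $O(h)$ of a point $\bar u\in\Sp^m$. Interpolate linearly in $r$ between $\bar u$, taken on $\{r\le d'/2\}$, and the values of $u(0)$ on the circle, and project to the sphere. Together with $u(0)$ on $\{r>d'\}$, this gives a locally Lipschitz map with energy $O(h^2)$. Smooth it inside $\{r<7d/4\}$ and project again to obtain $U(0)$. For $\partial_tU(0)$, take $\partial_tu(0)$ times a cutoff which is $0$ for $r\le7d/4$ and $1$ for $r\geq2d$.

The same construction outside large circles applies to any smooth data of finite energy. It gives classical data $(U^n,\partial_tU^n)(0)$ which agree with the given ones for $r\le n$ and satisfy $\norm{\partial(U^n-U)(0)}\to0$. By Proposition \ref{tao} and the finite speed of propagation, $U$ is global, it equals $u$ in the stated region, and $U^n=U$ for $r+|t|\le n$. By \eqref{ei},
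\begin{equation}\label{approx}
\norm{\partial(U^n-U)(t)}\to0\qquad\text{for each }t .
\end{equation}
So the bound in Proposition \ref{tao}(i) passes to the limit.
\end{proof}

The next lemma is the form of Proposition \ref{tao}(ii) that we need.

\begin{lem}\label{free}
Let $U$ be a wave map such that $\partial U(0)$ is dominated by an envelope $c$ with $\norm c_{\ell^2}\le\eps\ll1$. Put $\Psi=\Psi_0[U]$. There are Lipschitz matrix functions $G_j(x)$, $j\le0$, which satisfy \eqref{rec} at $t=0$ for all $j\le0$ and \eqref{gb} with $\nabla$ in place of $\partial$, such that $f:=\wt P_0(G_0\Psi(0))$ satisfies
\begin{equation}\label{freeest}
\norm{f-G_0\Psi(0)}+\sup_{t\in\R}\big\lVert\,|\Psi(t)|-|e^{-it|D|}f|\,\big\rVert\lesssim\eps c_0 .
\end{equation}
\end{lem}
\begin{proof}
First let the data be classical, fix $T$, and use the notation of Proposition \ref{tao}. The operators $Z_0$ and $\wt P_0$ have Schwartz kernels, so by \eqref{gb} their commutators with $G_0$ have norm $O(\eps)$ on $L^2$. Hence, up to errors $O(\eps c_0)$ in $L^2$, we have $f=G_0\Psi(0)$ and
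\[
(G_0\Psi)(t)=Z_0\partial w(t)=Z_0\partial w_L(t)=e^{-it|D|}Z_0\partial w(0)=e^{-it|D|}f,\qquad|t|\le T .
\]
Since $G_0$ is orthogonal up to $O(\eps)$, this gives \eqref{freeest} for $|t|\le T$.

In general, apply this to the approximations $U^n$ in \eqref{approx}, with the envelopes $c+c[\partial(U^n-U)(0)]$, with $T=n$ and with $N\geq n$. By \eqref{gb}, along a subsequence each $G_j^n(0,\cdot)$ converges locally uniformly. Also $B_j[U^n]\to B_j[U]$ pointwise and $f^n\to f$ in $L^2$. All the assertions pass to the limit.
\end{proof}

\section{The two-cone estimate}\label{sec3}

The main result of this section is the following.

\begin{prop}\label{twocone}
Let $u$ be a nonradiative wave map, and fix $t_0\in\R$, $y\in\R^2$ and $R>0$. Let $U^+$ and $U^-$ be wave maps such that
\begin{equation}\label{agree}
U^\pm=u\qquad\text{for }|x-y|\geq R/4+|t-(t_0\pm R)| .
\end{equation}
Suppose that an envelope $c$ with $\norm c_{\ell^2}\le\eps\ll1$ dominates $\partial U^\pm(t)$ for all $t$. Then for every $k$,
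\begin{equation}\label{twoconeest}
\norm{\Psi_k[U^+](t_0)}_{L^2(|x-y|>5R)}+\norm{P_k\partial U^+(t_0)}_{L^2(|x-y|>5R)}\lesssim\big(\eps+(2^kR)^{-1/2}\big)c_k .
\end{equation}
\end{prop}

It is important for Section \ref{sec4} that the right side contains $c_k$ rather than the full energy of $U^\pm$. We first collect some linear facts. Then we compare the gauges of $U^+$ and $U^-$ and prove \eqref{twoconeest}.

\subsection{Setup}
We begin with a locality property of Fourier multipliers.

\begin{lem}\label{local}
Let $a\in C_c^\infty(\R^2\setminus\{0\})$, and let the envelope $c$ dominate $f$. If two sets $A,A'\subset\R^2$ are at distance at least $d$, then
\[
\norm{a(2^{-k}D)f}_{L^2(A)}\lesssim_a\norm f_{L^2(\R^2\setminus A')}+(2^kd)^{-1}c_k .
\]
\end{lem}
\begin{proof}
Rescale to $k=0$. The claim is trivial for $d\le1$. Otherwise write the kernel of $a(D)$ as $\Delta K$ with $K$ Schwartz, and split it into $K_1=\Delta(\zeta(2x/d)K)$ and $K_2=\Delta K-K_1$. The kernel $K_1$ is bounded in $L^1$ and supported in $\{r<d\}$, so it contributes the first term. We have $|\widehat{K_2}(\xi)|\lesssim d^{-1}\min(|\xi|^2,|\xi|^{-2})$, so $\norm{K_2*f}\lesssim d^{-1}c_0$.
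\end{proof}

Let $f\in L^2$ have Fourier support in $1/4\le|\xi|\le4$. Its radiation field \cite{fried,lp} is
\[
F(q,\omega)=(2\pi)^{-3/2}\int_0^\infty e^{iq\lambda}\lambda^{1/2}\widehat f(\lambda\omega)\,d\lambda,\qquad(q,\omega)\in\R\times\Sp^1 ,
\]
and $\norm F_{L^2(\R\times\Sp^1)}=\norm f$. By stationary phase and density, $r^{1/2}(e^{-it|D|}f)(r\omega)$ is asymptotic in $L^2(dr\,d\omega)$ to $e^{-i\pi/4}F(r-t,\omega)$ as $t\to+\infty$, and to $e^{i\pi/4}F(-r-t,-\omega)$ as $t\to-\infty$. Therefore
\begin{equation}\label{asymp}
\lim_{t\to\pm\infty}\norm{e^{-it|D|}f}_{L^2(r>|t|-A)}=\norm F_{L^2(\pm q>-A)} .
\end{equation}

We realize $q$ as an operator, as in Mourre's commutator method \cite{mourre}. Fix $n\in C_c^\infty(\R^2;\R^2)$ with $n(\xi)=\xi/|\xi|$ for $1/8\le|\xi|\le8$, and put
\[
\Q=\tfrac12\big(x\cdot n(D)+n(D)\cdot x\big).
\]
On the Fourier side, $\Q$ generates the unitary group given by the flow of the vector field $n$. So $\Q$ is self-adjoint, and $e^{is\Q}$ preserves the space $\{f:(1+r)f\in L^2\}$.

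\begin{lem}\label{qlem}
Let $\Phi$ be a function on $\R$ with $\Phi'\in C_c^\infty$, and let $R\geq1$.
\begin{enumerate}[\rm(i)]
\item For $f$ and $F$ as above, $\norm{\Phi(\Q/R)f}\lesssim_\Phi\norm{\Phi(q/R)F}_{L^2(\R\times\Sp^1)}+R^{-1/2}\norm f$.
\item If $|h|+(1+r)|\nabla h|\le1$, then $\norm{[\Phi(\Q/R),h]}_{L^2\to L^2}\lesssim_\Phi R^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $|s|\le1/8$, the operator $e^{is\Q}$ translates $\lambda^{1/2}\widehat f(\lambda\omega)$ by $s$ in the variable $\lambda$. Hence $\langle e^{is\Q}f,f\rangle=\iint e^{isq}|F|^2\,dq\,d\omega$ for these $s$. So the spectral measure of $f$ and the measure $(\int|F|^2d\omega)\,dq$ give the same integral to every bounded function with Fourier support in $(-1/8,1/8)$. By convolution with a fixed Schwartz function, $|\Phi(q/R)|^2$ is uniformly within $O(1/R)$ of such a function. This proves (i).

The kernel of $[\Q,h]$ is $\frac12(x+x')\cdot\check n(x-x')\,(h(x')-h(x))$. It is bounded by a multiple of $(1+|x-x'|)^2|\check n(x-x')|$, so $[\Q,h]$ is bounded on $L^2$. It follows that $[e^{is\Q},h]$ has norm $O(|s|)$. Now (ii) follows from
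\[
\Phi(q)=\Phi(0)+\frac1{2\pi}\int\widehat{\Phi'}(s)\,\frac{e^{isq}-1}{is}\,ds .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{twocone}}
By translation and scaling, take $t_0=0$, $y=0$ and $k=0$. The estimate is trivial for $R\le1$, so let $R\geq1$. Apply Lemma \ref{free} to $U^\pm$ to obtain $\Psi^\pm$, $G_j^\pm$ and $f^\pm$. Let $F^\pm$ be the radiation field of $f^\pm$. We write $f\approx f'$ if $\norm{f-f'}\lesssim(\eps+R^{-1/2})c_0$.

\subsubsection*{Step 1. The absence of radiation}
For $\pm t\geq R$, we have $U^\pm=u$ in $\{r\geq|t|-3R/4\}$. The energy in this region tends to zero as $t\to\pm\infty$. By Lemma \ref{local},
\[
\limsup_{t\to\pm\infty}\norm{\Psi^\pm(t)}_{L^2(r>|t|-R/2)}\lesssim R^{-1}c_0 .
\]
Then \eqref{freeest} and \eqref{asymp} give $\norm{F^\pm}_{L^2(\pm q>-R/2)}\lesssim(\eps+R^{-1})c_0$. Fix a smooth $\Phi$ with $\Phi=0$ for $q\le-1/2$ and $\Phi=1$ for $q\geq1/2$, and put $\Gamma=\Phi(\Q/R)$. Lemma \ref{qlem}(i), applied to $\Phi$ and to $1-\Phi$, yields
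\begin{equation}\label{gam}
\Gamma f^+\approx0,\qquad\Gamma f^-\approx f^- .
\end{equation}

\subsubsection*{Step 2. Comparison of the gauges}
Put $W_j=G_j^-(G_j^+)^{-1}$. We claim that
\begin{equation}\label{wb}
|\nabla W_0(x)|\lesssim1/r\qquad\text{for }r\geq3R .
\end{equation}
By \eqref{rec},
\[
W_j-W_{j-1}=G_{j-1}^-\big(B_j[U^-]-B_j[U^+]\big)(G_j^+)^{-1}.
\]
At $t=0$, the difference $U^+-U^-$ is bounded by $2$ and supported in $\{r\le5R/4\}$. By the decay of the Littlewood--Paley kernels, both $B_j[U^-]-B_j[U^+]$ and $2^{-j}$ times its gradient are $O((2^jr)^{-2})$ for $r\geq3R$. Choose $j_0<0$ with $1/2<2^{j_0}r\le1$. Using \eqref{gb}, we get
\[
|\nabla W_0|\lesssim|\nabla W_{j_0}|+\sum_{j_0<j\le0}2^j(2^jr)^{-2}\lesssim1/r .
\]

\subsubsection*{Step 3. Conclusion}
Write $\chi_R=\chi_{0,R}$. Since $\partial(U^+-U^-)(0)$ is supported in $\{r\le5R/4\}$, Lemma \ref{local} gives $\chi_R\Psi^+(0)\approx\chi_R\Psi^-(0)$. By \eqref{freeest}, this means that $\chi_Rf^-\approx\chi_RW_0f^+$. By \eqref{wb}, Lemma \ref{qlem}(ii) applies to constant multiples of $\chi_R$ and of the entries of $\chi_RW_0$. Using \eqref{gam}, we obtain
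\[
\chi_Rf^-\approx\chi_R\Gamma f^-\approx\Gamma\chi_Rf^-\approx\Gamma\chi_RW_0f^+\approx\chi_RW_0\Gamma f^+\approx0 .
\]
Hence $\chi_R\Psi^+(0)\approx\chi_R\Psi^-(0)\approx0$. This bounds $\Psi^+(0)$ in $L^2(r>4R)$. The bound for $P_0\partial U^+(0)$ in $L^2(r>5R)$ follows from \eqref{inv} and the decay of the kernel of $\wt P_0\nabla|D|^{-1}$. \qed

\subsection{Summation over the high frequencies}
We also need a version of \eqref{twoconeest} which involves only $u$.

\begin{cor}\label{summed}
Let $u$ be a nonradiative wave map. Fix $t,y,R$, and suppose that
\[
\eps:=\max_{s\in\{t,t+2R\}}\norm{\partial u(s)}_{L^2(|x-y|>R/8)}\ll1 .
\]
Let $L\geq1$, and let $k$ satisfy $L\le2^kR<2L$. Then
\[
\norm{\partial u(t)}_{L^2(|x-y|>7R)}\lesssim(\eps+L^{-1/2})\eps+\norm{P_{\le k}(\chi_{y,R}\,\partial u(t+R))}.
\]
\end{cor}
\begin{proof}
Take $y=0$. Apply Lemma \ref{ext} with $d=R/8$ at the times $t$ and $t+2R$. This gives $U^-$ and $U^+$ as in Proposition \ref{twocone}, with $t_0=t+R$ and $\norm c_{\ell^2}\lesssim\eps$. By \eqref{ei}, it suffices to bound $f=\partial U^+(t_0)$ in $L^2(r>6R)$.

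Let $\wt\chi$ be a cutoff at scale $R$ which is $0$ for $r\le5R$ and $1$ for $r\geq6R$. For $j>k$, write $\wt\chi P_jf=\wt P_j(\wt\chi P_jf)+[\wt\chi,\wt P_j]P_jf$. The first terms are almost orthogonal, and the commutator has norm $O((2^jR)^{-1})$. By \eqref{twoconeest},
\[
\norm{\wt\chi P_{>k}f}\lesssim\Big(\sum_{j>k}\norm{\wt\chi P_jf}^2\Big)^{1/2}+L^{-1}\eps\lesssim(\eps+L^{-1/2})\eps .
\]
For the low frequencies, write $f=\chi_{0,R}\,\partial u(t_0)+(1-\chi_{0,R})f$. The last term is supported in $\{r\le4R\}$, so its image under $P_{\le k}$ is $O(L^{-1}\eps)$ in $L^2(r>6R)$.
\end{proof}

\section{Application of the two-cone estimate}\label{sec4}

In this section $u$ satisfies the assumptions of Theorem \ref{mthm2}. By \eqref{line}, it is nonradiative. Set
\[
M(T):=\sup_{0\le t\le T}\int\min(r/T,1)^2\,|\partial u(t,x)|^2\,dx .
\]
Our goal is the following weak form of Theorem \ref{mthm2}.

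\begin{prop}\label{weak}
There is $\kappa\in(0,1)$ such that $M(T)\lesssim T^{-\kappa}$ for all $T>0$.
\end{prop}

We first prove decay for the low frequencies of $\partial u$. Corollary \ref{summed} then gives decay in space.

\subsection{Setup}
By \eqref{hypa}, we can choose $y(t)$ with $\int_{|x-y(t)|>t^\alpha}e(t)\,dx\to0$ as $t\to+\infty$. We set $y(t)=0$ on an initial interval, after which this integral stays below $E/4$. By \eqref{ei}, $y$ is locally bounded. Therefore
\[
\delta(T):=\sup_{0\le t\le T}\norm{\partial u(t)}_{L^2(|x-y(t)|>T^\alpha)}\to0\qquad\text{as }T\to\infty .
\]
For large $T$, Lemma \ref{center} gives
\begin{equation}\label{drift}
|y(t)-y(t')|\lesssim T^\alpha+\delta(T)^2|t-t'|,\qquad t,t'\in[0,T].
\end{equation}

For $t\geq0$ and $\ell>0$, put
\[
\vartheta(t,\ell):=(t+\ell)^\alpha/\ell .
\]
This compares the size of the region holding the energy with the length $\ell$. Since $\vartheta\geq\ell^{\alpha-1}$, a small value of $\vartheta$ forces $\ell$ to be large. If $K\geq1$ and $t\le t'\le t+K\ell$, then
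\begin{equation}\label{theta}
\vartheta(t',\ell')\le2K\max\big(\ell/\ell',(\ell/\ell')^{1-\alpha}\big)\,\vartheta(t,\ell).
\end{equation}
We set $\gamma=\sigma/2$. Below, $L$ is a large constant, and implicit constants do not depend on $L$ unless indicated.

\subsection{The low frequencies}

\begin{lem}\label{low}
For all $t\geq0$ and $k\in\mathbb Z$, we have $b_k(t):=\norm{P_k\partial u(t)}\lesssim\vartheta(t,2^{-k})^\gamma$.
\end{lem}
\begin{proof}
Fix $t_0\geq0$ and $\ell=2^{-k}$, and suppose that $\vartheta:=\vartheta(t_0,\ell)\ll_L1$. Put
\[
T=t_0+L^3\ell,\qquad I=[t_0,T],\qquad d=T^\alpha\le L^3\vartheta\ell,\qquad\delta=\delta(T),\qquad y_0=y(t_0).
\]
Then $d/\ell\ll_L1$ and $\delta\ll_L1$. By \eqref{drift}, $|y(t)-y_0|\le\ell$ on $I$. We will prove that
\begin{equation}\label{contr}
b_k(t_0)\lesssim L^{-1/2}\beta,\qquad\text{where }\beta:=\sup_{t\in I}\sum_j2^{-\sigma|j-k|}b_j(t)+(d/\ell)^\sigma .
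\end{equation}
Write $\Psi=\Psi_k[u]$, $R=L\ell$ and $J=[t_0+L\ell,t_0+L^2\ell]$.

\emph{Step 1. Far from the center, $\Psi$ is small.} Let $t\in J$. Apply Lemma \ref{ext} at the times $t\pm R\in I$, with centers $y(t\pm R)$ and radius $d$. The resulting wave maps $U^\pm$ satisfy \eqref{agree} at the point $(t,y_0)$. At time $t\pm R$, the difference $\partial(U^\pm-u)$ is bounded in $L^2$ and supported in a disc of radius $2d$. By Bernstein's inequality,
\[
\norm{P_j\partial U^\pm(t\pm R)}\lesssim b_j(t\pm R)+\min(1,2^jd).
\]
So $\partial U^\pm$ are dominated at all times by an envelope $c$ with $\norm c_{\ell^2}\lesssim\delta$ and $c_k\lesssim\beta$. We apply Proposition \ref{twocone} to $U^\pm$. We also apply Lemma \ref{local} to $\partial(u-U^+)(t)$, which is supported in $\{|x-y_0|\le5R/4\}$. Together they give
\begin{equation}\label{far}
\norm{\Psi(t)}_{L^2(|x-y_0|>5R)}\lesssim L^{-1/2}\beta,\qquad t\in J .
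\end{equation}

\emph{Step 2. The evolution of $\Psi$ is almost free.} By \eqref{noether},
\[
(\partial_t+i|D|)\Psi=P_k(\Omega_\mu\,\partial^\mu P_{\le k}u)+\partial^\mu P_k(\Omega_\mu P_{>k}u).
\]
For $t\in I$, split $\Omega$ into its parts outside and inside $B(y(t),d)$. The first is $O(\delta)$ in $L^2$, and the second is $O(d)$ in $L^1$. We also have
\[
\norm{\partial P_{\le k}u}_{L^\infty}\lesssim\ell^{-1}\min(\beta,1),\qquad\norm{P_{>k}u}\lesssim\ell\beta,\qquad\norm{P_{>k}u}_{L^\infty}\lesssim1 .
\]
Since $P_k$ maps $L^1$ to $L^2$ with norm $O(1/\ell)$, it follows that
\[
\ell\,\norm{P_k(\Omega_\mu\,\partial^\mu P_{\le k}u)}+\norm{P_k(\Omega\,P_{>k}u)}\lesssim\delta\beta+d/\ell\le\big(\delta+(d/\ell)^{1-\sigma}\big)\beta .
\]
We use Duhamel's formula and integrate by parts in the term with a time derivative. For $t\in J$ we get
\begin{equation}\label{almostfree}
\norm{\Psi(t)-e^{-i(t-t_0)|D|}\Psi(t_0)}\lesssim L^2\big(\delta+(d/\ell)^{1-\sigma}\big)\beta\le L^{-1/2}\beta .
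\end{equation}

\emph{Step 3. Proof of \eqref{contr}.} Free waves satisfy the local energy estimate
\[
\int_\R\norm{e^{-it|D|}f}_{L^2(r<R)}^2\,dt\lesssim R\norm f^2 ,
\]
which follows from Plancherel's theorem in $t$ and the trace inequality for circles. As $|J|\gtrsim LR$, there is $t\in J$ at which the norm of $e^{-i(t-t_0)|D|}\Psi(t_0)$ in $L^2(|x-y_0|<5R)$ is $O(L^{-1/2}\beta)$. By \eqref{far} and \eqref{almostfree}, its norm outside this disc obeys the same bound. Its full norm is $b_k(t_0)$, so \eqref{contr} holds.

\emph{Step 4. Iteration.} For $a>0$, let
\[
N_a:=\sup_{t\geq0,\ j\in\mathbb Z}\frac{b_j(t)}{\vartheta(t,2^{-j})^\gamma+a}<\infty .
\]
By \eqref{theta} and $\gamma<\sigma$, we have $\beta\lesssim L^{3\gamma}N_a(\vartheta^\gamma+a)+L^{3\sigma}\vartheta^\sigma$. Since $3\gamma<1/4$, we can fix $L$ so large that \eqref{contr} gives
\[
b_k(t_0)\le\tfrac12N_a(\vartheta^\gamma+a)+C_L\vartheta^\gamma .
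\]
If $\vartheta$ is not small in terms of $L$, this inequality also holds, because $b_k\le\sqrt{2E}$. Hence $N_a\le2C_L$. Now let $a\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{weak}}
Put $h(t,R)=\norm{\partial u(t)}_{L^2(|x-y(t)|>R)}$. We claim that
\begin{equation}\label{hb}
h(t,R)\lesssim\vartheta(t,R)^\gamma,\qquad t\geq0,\ R>0 .
\end{equation}
Suppose that $\vartheta:=\vartheta(t,R)\ll_L1$. By \eqref{drift}, $|y(t+2R)-y(t)|\le R/16$. So the number $\eps$ in Corollary \ref{summed}, with $y=y(t)$, satisfies
\[
\eps\le\max_{s\in\{t,t+2R\}}h(s,R/16)\le\delta(t+2R)\ll_L1 .
\]
Let $L\le2^kR<2L$. For $j>k$, writing $P_jf$ as a divergence shows that $\norm{P_{\le k}(\chi_{y,R}P_jf)}\lesssim2^{k-j}\norm{P_jf}$. By Lemma \ref{low} and \eqref{theta},
\[
\norm{P_{\le k}(\chi_{y,R}\,\partial u(t+R))}\lesssim\sum_j\min(1,2^{k-j})\,b_j(t+R)\lesssim_L\vartheta^\gamma .
\]
The convergence of this sum as $j\to-\infty$ uses $\alpha<1$. Corollary \ref{summed} now gives
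\[
h(t,7R)\le CL^{-1/2}\max_{s\in\{t,t+2R\}}h(s,R/16)+C_L\vartheta^\gamma ,
\]
and this also holds when $\vartheta$ is not small. By \eqref{theta}, both $\vartheta$ and $\vartheta(s,R/16)$ are $O(\vartheta(t,7R))$. We fix $L$ large and apply Step 4 of the previous proof to $\sup h(t,R)/(\vartheta(t,R)^\gamma+a)$. This proves \eqref{hb}.

Let $T$ be large, $R=T^{(1+\alpha)/2}$ and $\kappa=\gamma(1-\alpha)$. For $0\le t\le T$, \eqref{hb} gives $h(t,R)^2\lesssim T^{-\kappa}$. Then Lemma \ref{center} gives $|y(t)|\lesssim R+T^{1-\kappa}$. Hence
\[
M(T)\lesssim T^{-2}(R+T^{1-\kappa})^2+T^{-\kappa}\lesssim T^{-\kappa}.
\]
For bounded $T$ we use $M(T)\le2E$. \qed

\section{Proof of the main theorems}\label{sec5}

We first record two consequences of \eqref{second}. We then prove Theorem \ref{mthm2} in Section \ref{sec5.2} and Theorem \ref{mthm1} in Section \ref{sec5.3}.

\subsection{Two virial inequalities}

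\begin{lem}\label{vir}
Let $u$ be a wave map.
\begin{enumerate}[\rm(i)]
\item If $I'$ is a compact subinterval of an open interval $I$, then
\[
\int_{I'}\norm{\partial_tu}^2\,dt\lesssim_{I,I'}\int_I\int\min(r,1)^2|\partial u|^2\,dx\,dt .
\]
\item If $M(T)\to0$ as $T\to\infty$, then
\[
M(1)\lesssim\int\min(r,1)^2|\partial u(0)|^2dx+\sup_{0\le t\le1}\int_{r>1/4}|\partial u|^2dx+\int_0^\infty\!\!\int_{r>(1+t)/4}\frac{|\partial u|^2}{1+t}\,dx\,dt .
\]
\end{enumerate}
The constants do not depend on $u$.
\end{lem}
\begin{proof}
For (i), take $a\in C_c^\infty(I)$ with $a=1$ on $I'$, and integrate \eqref{second} in time with $\psi=a(t)^2\zeta(x)r^2/2$. For $r\le1$,
\[
\Theta^{\mu\nu}\partial_\mu\partial_\nu\psi=a^2|\partial_tu|^2+4aa'\,x\cdot p+\tfrac12(a^2)''r^2e\geq\tfrac12a^2|\partial_tu|^2-Cr^2e .
\]
For $r\geq1$ the left side is $O(e)$. This proves (i).

For (ii), use \eqref{rho} with $T=1$. Let $\psi=\zeta(4x/\tau)(\tau-\rho)$ and $V(t)=\int\psi e\,dx$. We have $0\le\psi\le r^2/\tau$ and $|\partial^2\psi|\lesssim1/\tau$, and $\psi\geq r^2/(2\tau)$ for $r\le\tau/4$. By \eqref{second} and \eqref{mor},
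\[
V''(t)\geq-\mathcal E(t),\qquad\mathcal E(t):=\frac C{1+t}\int_{r>(1+t)/4}e\,dx .
\]
We may assume that $\mathcal E$ is integrable. Then $V'(t)-\int_t^\infty\mathcal E$ is nondecreasing. It is never positive, since $V(t)\lesssim\tau M(\tau)=o(t)$. So $V(t)\le V(0)+\int_0^\infty\mathcal E$ for $0\le t\le1$, and (ii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{mthm2}}\label{sec5.2}
Let $0<\eta<1$, and suppose for a contradiction that $T^{2-\eta}M(T)$ is unbounded.

We choose scales in the manner of P\'olya peaks. Put $\Lambda(S)=\min(S^{2-\eta},S^\kappa)$. By Proposition \ref{weak}, for each $n$ the function $T\mapsto M(T)\Lambda(T/n)$ is bounded. Choose $T_n$ at which it is at least half of its supremum. Then
\[
4E\,T_n^{2-\eta}\geq2n^{2-\eta}M(T_n)\Lambda(T_n/n)\geq\sup_{T\le n}T^{2-\eta}M(T).
\]
So $T_n\to\infty$, and $M_n:=M(T_n)$ is positive and tends to zero. Since $\Lambda(SS')\geq\Lambda(S)\Lambda(S')$, we also have $M(ST_n)\le2M_n/\Lambda(S)$ for all $S>0$. Put
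\[
u_n(t,x)=u(T_nt,T_nx),\qquad f_n=M_n^{-1/2}\partial u_n .
\]
Then
\begin{equation}\label{fn}
\int\min(r/S,1)^2|f_n(t,x)|^2\,dx\le\frac2{\Lambda(S)},\qquad0\le t\le S .
\end{equation}
In particular,
\begin{equation}\label{fn2}
\int_{r>(1+t)/4}|f_n(t,x)|^2\,dx\le32(1+t)^{-\kappa},\qquad t\geq0 .
\end{equation}

\subsubsection*{Step 1. The weak limit vanishes}
Let $\mathcal O=\{t>0,\ r>0\}$. Let $\bar u_n$ be the mean of $u_n$ over a fixed closed ball in $\mathcal O$, and put $\phi_n=M_n^{-1/2}(u_n-\bar u_n)$. By \eqref{fn} and Poincar\'e's inequality, along a subsequence $\phi_n\rightharpoonup\phi$ in $H^1_{\rm loc}(\mathcal O)$, and $u_n$ tends almost everywhere to a constant $\bar u\in\Sp^m$.

By Lemma \ref{vir}(i), $\partial_t\phi_n$ is bounded in $L^2_{\rm loc}(\{t>0\})$, so $\partial_t\phi$ belongs to this space. By \eqref{fn}, so does $r\nabla\phi$. By Hardy's inequality, so does $\phi$.

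Since $u_n\cdot\partial_\mu u_n=0$, we have
\[
M_n^{-1/2}\,\Omega_\mu[u_n]\,\bar u=\big((\bar u-u_n)\cdot\partial_\mu\phi_n\big)u_n-(u_n\cdot\bar u)\,\partial_\mu\phi_n\rightharpoonup-\partial_\mu\phi .
\]
This convergence holds in $L^2_{\rm loc}(\mathcal O)$, and for $\mu=0$ it holds in $L^2_{\rm loc}(\{t>0\})$. By \eqref{noether}, we get $\iint\phi\,\Box\psi=0$ for every $\psi\in C_c^\infty(\{t>0\})$ with $\nabla\psi=0$ near $\{r=0\}$.

For a general test function $\psi$, apply this to $\psi-\psi_d$, where $\psi_d=\zeta(x/d)(\psi(t,x)-\psi(t,0))$. As $d\to0$, the functions $\Box\psi_d$ stay bounded in $L^2$ and their supports shrink to the axis. So $\iint\phi\,\Box\psi_d\to0$, and $\Box\phi=0$ in all of $\{t>0\}$.

The identity $\iint\psi(|\nabla\phi|^2-|\partial_t\phi|^2)=\frac12\iint|\phi|^2\Box\psi$, applied to mollifications of $\phi$, now shows that $\nabla\phi\in L^2_{\rm loc}(\{t>0\})$. In view of \eqref{fn2}, $\phi$ is a free wave of finite energy whose energy in $\{r>(1+t)/4\}$ tends to zero. The energy of such a wave in $\{r<t/2\}$ always tends to zero as well. Hence $\partial\phi=0$.

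\subsubsection*{Step 2. Strong convergence away from the axis}
We have $|\Box\phi_n|\le M_n^{1/2}|f_n|^2$. So for $\varphi\in C_c^\infty(\R^2\setminus\{0\})$, the functions $t\mapsto\int f_n\varphi\,dx$ are uniformly Lipschitz on each interval $[0,S]$. By Step 1 they tend to zero uniformly there.

Fix $R,S>0$. By \eqref{fn}, the functions $\chi_{0,R}f_n(t+R)$ with $0\le t\le S$ are bounded in $L^2$, and their tails at spatial infinity are uniformly small. We have just seen that they tend weakly to zero, uniformly in $t$. The operator $P_{\le k}$ is compact on functions supported in a fixed disc. Therefore, for each $k$,
\[
\sup_{0\le t\le S}\norm{P_{\le k}(\chi_{0,R}f_n(t+R))}\to0 .
\]
Now apply Corollary \ref{summed} to $u_n$ with $y=0$. By \eqref{fn}, we have $\eps\lesssim_{R,S}M_n^{1/2}$. We divide by $M_n^{1/2}$, let $n\to\infty$, and then let $L\to\infty$. This gives
\begin{equation}\label{strong}
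\lim_{n\to\infty}\sup_{0\le t\le S}\norm{f_n(t)}_{L^2(r>7R)}=0\qquad\text{for all }R,S>0 .
\end{equation}

\subsubsection*{Step 3. The contradiction}
Apply Lemma \ref{vir}(ii) to $u_n$ and divide by $M_n$. The left side equals $1$. The last two terms on the right tend to zero, by \eqref{strong}, \eqref{fn2} and dominated convergence. For the first term, \eqref{strong} and \eqref{fn} give, for every $S\in(0,1)$,
\[
\limsup_{n\to\infty}\int\min(r,1)^2|f_n(0)|^2dx=\limsup_{n\to\infty}\int_{r\le S}r^2|f_n(0)|^2dx\le2S^\eta .
\]
So this term tends to zero too, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{mthm1}}\label{sec5.3}
By Lemma \ref{boost}, we may assume $\Pi=0$. Then \eqref{line} holds with $v=0$ in both time directions. Theorem \ref{mthm2} with $\eta=1/2$ gives $\int_{r>T}e(0)\,dx\lesssim T^{-3/2}$, and therefore
\begin{equation}\label{moment}
\int r\,e(0,x)\,dx<\infty .
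\end{equation}

Fix $T>0$ and $a\in[T/4,T/2]$, and use the notation \eqref{rho}. The current $J^\mu=\Theta^{\mu\nu}\partial_\nu\rho$ has divergence $-\rho^{-1}|Xu|^2$, and
\[
J^0=\frac{\tau e-x\cdot p}\rho\geq\Big(\frac{\tau-r}{\tau+r}\Big)^{1/2}e .
\]
By \eqref{line}, $\liminf_{t\to\infty}\int_{r<t+a}J^0\,dx\geq E$. The divergence theorem in $\{t>0,\ r<t+a\}$ then gives
\begin{equation}\label{mono}
\int_0^\infty\!\!\int_{r<t+a}\frac{|Xu|^2}\rho\,dx\,dt\le\int_{r<a}\frac{Te(0)-x\cdot p(0)}{\sqrt{T^2-r^2}}\,dx-E+\mathcal F(a).
\end{equation}
Here, with $Y=\partial_t+\partial_r$ and $\theta$ the polar angle,
\[
\mathcal F(a)=\int_0^\infty\!\!\int_{r=t+a}\Big(\frac{\tau+r}{2\rho}|Yu|^2+\frac{\tau-r}{2\rho}\,\frac{|\partial_\theta u|^2}{r^2}\Big)\,r\,d\theta\,dt .
\]
The weight of $|Yu|^2$ is unbounded, so the energy does not control $\mathcal F(a)$. We use the conservation laws of the Lorentz boosts instead.

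\begin{lem}\label{flux}
We have $\displaystyle\int_{T/4}^{T/2}\mathcal F(a)\,da\lesssim\int_{r>T/8}r\,e(0,x)\,dx$.
\end{lem}
\begin{proof}
On the cone $r=t+a$, the two weights in $\mathcal F(a)$ are $O(1+\sqrt{t/T})$ and $O(1)$ respectively. Without weights, the flux is at most $2\int_{r>a}e(0)\,dx$, by the energy identity. So it remains to prove
\begin{equation}\label{flux2}
\int_T^\infty\!\!\int_{T/4\le r-t\le T/2}\sqrt{t/T}\,|Yu|^2\,dx\,dt\lesssim\int_{r>T/8}r\,e(0)\,dx .
\end{equation}

Let $\omega\in\Sp^1$, $b>0$ and $Y_\omega=\partial_t+\omega\cdot\nabla$. The current $(x\cdot\omega-b)\Theta^{\mu0}-t\,\Theta^{\mu i}\omega_i$ is divergence free. We integrate it over $\{t\geq0,\ x\cdot\omega\geq t+b,\ r\le N-t\}$. In this region the vector $(x\cdot\omega-b,t\omega)$ is causal and future directed, so the outgoing flux through $\{r=N-t\}$ is nonnegative. Letting $N\to\infty$, we get
\[
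\int_0^\infty\!\!\int_{x\cdot\omega=t+b}t\,|Y_\omega u|^2\,d\mathcal H^1(x)\,dt\le\int_{r>b}r\,e(0)\,dx .
\]
We integrate this over $b\in[T/8,T/2]$ and $\omega\in\Sp^1$:
\begin{equation}\label{flux3}
\int_0^\infty\!\!\int t\int_{\{\omega:\ T/8\le x\cdot\omega-t\le T/2\}}|Y_\omega u|^2\,d\omega\,dx\,dt\lesssim T\int_{r>T/8}r\,e(0)\,dx .
\end{equation}

Fix $(t,x)$ in the domain of \eqref{flux2}, and let $\varphi$ be the angle from $x/r$ to $\omega$. The set of $\omega$ in \eqref{flux3} contains the arc $|\varphi|\le\varphi_0:=\frac14\sqrt{T/t}$. The even part of $Y_\omega u$ in $\varphi$ is $Yu-z\,\partial_ru$, where $z=1-\cos\varphi$. Put $z_0=1-\cos\varphi_0$. Since $dz\le\varphi_0\,d\varphi$,
\[
\int_{|\varphi|\le\varphi_0}|Y_\omega u|^2\,d\varphi\geq\frac2{\varphi_0}\int_0^{z_0}|Yu-z\,\partial_ru|^2\,dz\gtrsim\frac{z_0}{\varphi_0}|Yu|^2\gtrsim\sqrt{T/t}\,|Yu|^2 .
\]
Inserting this into \eqref{flux3} proves \eqref{flux2}.
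\end{proof}

Put $u_\pm(t,x)=u(\pm t,x)$. Both \eqref{mono} and Lemma \ref{flux} apply to $u_+$ and to $u_-$. When we add the two versions of \eqref{mono}, the terms with $p(0)$ cancel. Moreover, $T/\sqrt{T^2-r^2}-1\lesssim r^2/T^2$ for $r\le T/2$. Integrating over $a\in[T/4,T/2]$, we obtain
\[
\sum_\pm\int_0^\infty\!\!\int_{r<t+T/4}\frac T\rho\,|Xu_\pm|^2\,dx\,dt\lesssim\int\min(r^2/T,r)\,e(0,x)\,dx .
\]
Let $T\to\infty$. The right side tends to zero by \eqref{moment} and dominated convergence. The integrands on the left converge pointwise to $|\partial_tu_\pm|^2$. By Fatou's lemma, $\partial_tu\equiv0$, so $u$ is a harmonic map. \qed

\begin{thebibliography}{99}

\bibitem{chs} X. Chen, J. Holmer and S. Shen, \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.

\bibitem{cks} R. C\^ote, C. Kenig and W. Schlag, \emph{Energy partition for the linear radial wave equation}, Math. Ann. 358 (2014), 573--607.

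\bibitem{djkm} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Universality of blow up profile for small blow up solutions to the energy critical wave map equation}, Int. Math. Res. Not. (2018), 6961--7025; arXiv:1612.04927.

\bibitem{dkmm} T. Duyckaerts, C. Kenig, Y. Martel and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022), 779--871.

\bibitem{dkm1} T. Duyckaerts, C. Kenig and F. Merle, \emph{Universality of blow-up profile for small radial type II blow-up solutions of the energy-critical wave equation}, J. Eur. Math. Soc. 13 (2011), 533--599.

\bibitem{dkm2} T. Duyckaerts, C. Kenig and F. Merle, \emph{Solutions of the focusing nonradial critical wave equation with the compactness property}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 15 (2016), 731--808.

\bibitem{fried} F. G. Friedlander, \emph{Radiation fields and hyperbolic scattering theory}, Math. Proc. Cambridge Philos. Soc. 88 (1980), 483--515.

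\bibitem{grinis} R. Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. 352 (2017), 641--702.

\bibitem{hk} S. Hwang and K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}, arXiv:2603.01793.

\bibitem{jendrej} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019), 55--118.

\bibitem{jl1} J. Jendrej and A. Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. 213 (2018), 1249--1325.

\bibitem{jl2} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025); arXiv:2106.10738.

\bibitem{kv} R. Killip and M. Visan, \emph{The defocusing energy-supercritical nonlinear wave equation in three space dimensions}, Trans. Amer. Math. Soc. 363 (2011), 3893--3934.

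\bibitem{ks} J. Krieger and W. Schlag, \emph{Concentration compactness for critical wave maps}, EMS Monographs in Mathematics, 2012.

\bibitem{lp} P. D. Lax and R. S. Phillips, \emph{Scattering theory}, Academic Press, 1967.

\bibitem{mm} Y. Martel and F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation}, J. Math. Pures Appl. 79 (2000), 339--425.

\bibitem{mourre} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981), 391--408.

\bibitem{shatah} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988), 459--469.

\bibitem{st} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010), 231--264.

\bibitem{tao2} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001), 443--544.

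\bibitem{tao3} T. Tao, \emph{Global regularity of wave maps III. Large energy from $\R^{1+2}$ to hyperbolic spaces}, arXiv:0805.4666.

\bibitem{tataru} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. 123 (2001), 37--77.

\end{thebibliography}

\end{document}
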